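# Enumerative mirror symmetry for intrinsic mirrors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gross and Siebert attach a candidate mirror family to a maximal degeneration of Calabi–Yau manifolds, and Tseng and You give an orbifold variant. For semistable degenerations with trivial canonical bundle, we prove that both families satisfy genus-zero mirror symmetry. The generic fibre has canonical singularities, and its normalized volume form satisfies the quantum differential equations of the original manifold. For threefolds the mirror map is trivial and the Yukawa coupling is the generating series of genus-zero Gromov–Witten invariants. As a consequence, this series converges.

## 1. Introduction

### 1.1 Setting

Let $g:X\to C$ be a morphism from a smooth complex projective variety of dimension $d+1\ge2$ onto a smooth curve. Fix $0\in C$ and suppose that $D=g^{-1}(0)_{\rm red}=D_1+\dots+D_n$ has simple normal crossings. Write $D_\tau=\bigcap_{i\in\tau}D_i$. We call $X$ a *model* if:

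1. the general fibre $Y$ is connected and $H^i(Y,\mathcal O_Y)=0$ for $0<i<d$;
2. $K_X+D$ is trivial in a neighbourhood of $D$;
3. every nonempty $D_\tau$ is connected, and some $D_\tau$ is a point.

A model is *semistable* if $g^*0=D$. Semistability and connectedness of strata can be arranged by base change and toroidal blow-ups [KKMS]. This is therefore the classical setting of a maximally unipotent Kulikov degeneration. No toric structure is assumed.

Fix an affine neighbourhood $C^\circ$ of $0$ over which $K_X+D$ is trivial and $g$ is smooth away from $D$. Let $\Gamma\subset H_2(X,\mathbb Z)/\text{torsion}$ be generated by the curves in the fibres over $C^\circ$. Let $P\subset\Gamma$ be a finitely generated saturated monoid without nonzero units that contains the classes of these curves. Put $\mathbb K=\operatorname{Frac}\mathbb C[[P]]$. Each $H\in H^2(X,\mathbb C)$ defines a derivation by $\partial_HQ^\beta=(H\cdot\beta)Q^\beta$.

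**The mirror.** Let $R$ be either the ring of theta functions $R^{\log}$ of Gross–Siebert [GS], or the orbifold ring $R^{\rm orb}$ of [TY], studied in [Y1]. The generic fibre of the mirror family is
$$\check Y=\operatorname{Proj}(R\otimes\mathbb K).$$
For a semistable model, the fibre at $Q=0$ is a union of coordinate $\mathbb P^d$'s. Let $\Omega$ be the generator of the relative dualizing sheaf whose period over the compact torus in one of these is $(2\pi i)^d$. It is constructed in §3.

**The quantum connection.** Let $\mathbb H^j$ be the image of $H^{2j}(X,\mathbb C)\to H^{2j}(Y,\mathbb C)$, and put $\mathbb H=\bigoplus_j\mathbb H^j$. The small quantum product of $Y$ defines the connection $\nabla_H=\partial_H+H\star$ on $\mathbb H\otimes\mathbb K$. It preserves the pairing
$$\langle\gamma,\gamma'\rangle=(-1)^j\int_Y\gamma\gamma'\qquad(\gamma\in\mathbb H^j).$$
Let $\mathcal A$ be the subconnection generated by $1$.

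### 1.2 Results

In the following statements $X$ is a semistable model and $R$ is either ring.

**Theorem A.** *$\check Y$ is a geometrically integral normal variety with trivial dualizing sheaf and canonical singularities.*

Thus $\Omega$ is a regular form on any resolution $W$ of $\check Y$. Let $\mathcal V\subset H^d_{\rm dR}(W/\mathbb K)$ be the subspace it generates under the Gauss–Manin connection.

**Theorem B.**

*(a) There is a horizontal surjection $\Psi:\mathcal A\to\mathcal V$ with $\Psi(1)=\Omega$. That is, every quantum differential operator of $Y$ is a Picard–Fuchs operator of $\Omega$. Moreover, $\mathcal A$ contains the point class, and $c_0=\int_W\Omega\wedge\Psi(\mathrm{pt})$ is a nonzero complex number.*

*(b) Let $\mathbb H'\subset\mathbb H$ be the subring generated by $\mathbb H^1$. Suppose $\mathbb H'\otimes\mathbb K$ is stable under all $H\star$. Then $\mathcal A=\mathbb H'\otimes\mathbb K$, the map $\Psi$ multiplies pairings by $c_0$, and*
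$$\int_W\Omega\wedge\nabla_{H_1}\cdots\nabla_{H_d}\Omega=c_0\int_YH_1\star\cdots\star H_d .$$
*If in addition the pairing on $\mathbb H'$ is nondegenerate, then $\Psi$ is an isomorphism and takes $\mathbb H'^{\le j}\otimes\mathbb K$ onto the Hodge piece $F^{d-j}\mathcal V$.*

For $d=3$, the monodromy on $H^2(Y)$ is finite, and it is trivial around $0$. After a base change unramified over $0$, the map $H^2(X)\to H^2(Y)$ is therefore onto. Hard Lefschetz then gives $\mathbb H'=H^{\rm ev}(Y)$, so all the hypotheses of (b) hold. Write $\mathrm{GW}_\beta$ for the genus-zero invariants of $Y$.

**Corollary C.** *Let $d=3$ and let $H^2(X)\to H^2(Y)$ be onto. Then $\Psi$ identifies the A-model variation of Hodge structure on $H^{\rm ev}(Y)$ with $\mathcal V$. With no change of variables,*
$$\frac1{c_0}\int_W\Omega\wedge\nabla_{H_1}\nabla_{H_2}\nabla_{H_3}\Omega=\int_YH_1H_2H_3+\sum_{\beta\ne0}(H_1\cdot\beta)(H_2\cdot\beta)(H_3\cdot\beta)\,\mathrm{GW}_\beta\,Q^\beta .$$

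**Corollary D.** *If a Calabi–Yau threefold $Y$ is the general fibre of a model, then $|\mathrm{GW}_\beta|\le M^{\deg\beta}$ for some constant $M$. Its genus-zero potential therefore converges.*

We do not treat the non-minimal degenerations that are also allowed in [GS]. We also make no claim about integral structures, or about whether $\mathcal V$ is all of $H^d(W)$.

### 1.3 Previous results

The prediction of Candelas, de la Ossa, Green and Parkes was proved for toric complete intersections by computing both sides [Gi, LLY]. It also follows from homological mirror symmetry in the cases where that is known [GPS].

Gross and Siebert [GS] left open whether their family is a mirror in this sense. The closest results are the following.

- Ruddat and Siebert [RS] computed the periods over tropical $1$-cycles for mirrors of toric degenerations, and showed that their mirror map is trivial.
- Goncharov [Go] compared intrinsic mirrors with those families in dimension at most two.
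- Mandel [Ma], Johnston [J2] and You [Y2] obtained period identities for Landau–Ginzburg mirrors of Fano varieties.
- Van Garrel and Siebert [vGS] recently recovered the invariants of $K_{\mathbb P^2}$ from a period of its intrinsic mirror, under an analyticity assumption. They describe the general problem as a challenge of almost two decades.
- Bai and Haney [BH] proved one half of homological mirror symmetry for a Floer-theoretic analogue of the intrinsic mirror, for certain toric degenerations.

On singularities, generic smoothness is known for mirrors of log Calabi–Yau surfaces [GHK], and it fails for log Calabi–Yau threefolds [Po]. Log canonicity is known for mirrors of affine varieties containing a torus [KY].

Convergence was known in cases accessible by torus localization or explicit mirror formulas; see [Ir]. The best general bound, due to McLean [Mc], is factorial in the degree.

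### 1.4 Method

We compute no period and no invariant. The relative quantum connection, differentiated in the directions of the theta functions, is a module over a Weyl algebra and is supported on the mirror. We map it to the local cohomology module that contains $\Omega$. The map is constructed at $Q=0$ and extended by flatness. A degree bound makes it algebraic.

The construction at $Q=0$ inverts the theta functions of a zero-dimensional stratum. This is an algebraic form of You's mid-age markings [Y1], and Lemma 4.1(ii) is modelled on his theorem on independence of the stratum. We do not use his results. The Weyl algebra viewpoint is related to the Fourier–Laplace transforms of Pomerleano and Seidel [PS]. Approximating $R^{\log}$ by orbifold rings is Johnston's technique [J1]. Lemma 6.1 combines the minimal rational curve argument of Kollár and Ruan with a freeness argument as in [KY].

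## 2. Inputs

### 2.1 The dual complex

For a model $X$, let $\Sigma=\{\tau:D_\tau\ne\emptyset\}$ and $B=\{p\in\mathbb N^n:\operatorname{supp}p\in\Sigma\}$. The complex $\Sigma$ is pure of dimension $d$. It and all its links are rational homology spheres [NX, KX].

We write $\sigma$ for *facets*, which have $d+1$ elements, and $\rho$ for *walls*, which have $d$. Each wall lies in two facets, and any two facets are connected through walls.

Let $R_0=\mathbb C[y_1,\dots,y_n]/I_0$ be the Stanley–Reisner ring, with basis $y^p$ for $p\in B$. By Stanley's criterion it is Gorenstein. Its codimension is $c=n-d-1$. Put $y_\tau=\prod_{i\in\tau}y_i$ and $e_\tau=\sum_{i\in\tau}e_i$.

### 2.2 Coefficients

Give $Q^\beta$ the *weight* $(D_i\cdot\beta)_i\in\mathbb Z^n$, and give $y_i$ the weight $e_i$. If $g^*0=\sum m_iD_i$, the *height* of a weight $k$ is $\sum m_ik_i$. Each $Q^\beta$ has height zero.

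Let $\Lambda\subset\mathbb C[[P]]$ be the span of the homogeneous series. It is finitely generated over its weight-zero part, which is a complete Noetherian local ring. So $\Lambda$ is Noetherian and the graded Nakayama lemma applies.

Fix $A\in H^2(X,\mathbb Z)$ positive on $P\setminus0$. Put
$$\mathfrak m_N=(Q^\beta:A\cdot\beta>N),\qquad\mathfrak m=\mathfrak m_0 .$$
A subscript $N$ on a ring or free module denotes reduction modulo $\mathfrak m_N$. In particular $\Lambda_0=\mathbb C$.

### 2.3 Relative quantum cohomology

We use the genus-zero theory of [TY]. Its invariants are the normalized Gromov–Witten invariants of the root stacks of $X$ along the $D_i$, for large pairwise coprime orders.

We keep only fibre classes. The theory is then local over $C$, so we may replace $H^{\rm ev}(X)$ by its image in $H^{\rm ev}(g^{-1}\Delta)$ for a small disc $\Delta\ni0$. Only classes in $P$ then contribute. With this convention for $k=0$, the state space is
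$$\mathfrak H=\bigoplus_{k\in\mathbb Z^n}H^{\rm ev}(D_{\operatorname{supp}k}).$$
For $\gamma\in H^{2j}$, the element $[\gamma]_k$ has weight $k$ and *degree* $j+\#\{i:k_i<0\}$. The degree-zero part has the basis $\vartheta_p=[1]_p$, $p\in B$. Write $\vartheta_i=\vartheta_{e_i}$.

Let $\star_x$ be the big quantum product at the point $\sum x_i\vartheta_i$. Give $x_i$ weight $-e_i$ and degree $1$, and give $Q^\beta$ degree $0$. We need four properties.

**(Q1)** The product $\star_x$ is commutative, associative, and homogeneous for both weight and degree. Hence it is polynomial in $x$. The operators
$$y_i=\frac{\partial}{\partial x_i}+\vartheta_i\star_x,\qquad\nabla_H=\partial_H+H\star_x$$
all commute. Modulo $\mathfrak m$, the operator $H\star_x$ is $H\cup$. These statements are the WDVV, dimension and divisor axioms of [TY].

**(Q2)** Modulo $(\mathfrak m,x)$, the product is the Chen–Ruan product. Thus $\vartheta_i\cdot[\gamma]_k=[\gamma']_{k+e_i}$, where $\gamma'$ is the restriction of $\gamma$ if $k_i=0$, its Gysin image if $k_i=-1$, and $\gamma$ itself otherwise.

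**(Q3)** Let $\operatorname{res}:\mathfrak H\to\mathbb H$ be restriction to $Y$ on the summand $k=0$, and zero on the other summands. Then
$$\operatorname{res}(\vartheta_i\star_xa)=0,\qquad\operatorname{res}(H\star_xa)=H\star\operatorname{res}(a).$$
Indeed, a connected fibre curve meeting $D$ lies in $D$, and virtual classes restrict to the virtual classes of the smooth fibres.

**(Q4)** On the summand $k=0$, the kernel of $\operatorname{res}$ is spanned by Gysin images from the $D_i$. Indeed, by the Clemens–Schmid sequence (or the decomposition theorem) it consists of classes supported on $D$, and [De, 8.2.8] applies.

The degree-zero part $R^{\rm orb}=\bigoplus_p\Lambda\vartheta_p$ is a subring, and its product is independent of $x$. Its structure constants are $\langle\vartheta_p,\vartheta_q,[\mathrm{pt}]_{-r}\rangle_\beta$.

### 2.4 The logarithmic ring

The ring $R^{\log}=\bigoplus_p\Lambda\vartheta_p$ of [GS] has punctured invariants as its structure constants. Like $R^{\rm orb}$, it is graded by weight, and it reduces to $R_0$ modulo $\mathfrak m$, with $\vartheta_p\mapsto y^p$.

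A smooth projective toroidal modification $\pi:\tilde X\to X$ is again a model. It corresponds to a subdivision of the cone over $\Sigma$, which identifies $\tilde B$ with $B$.

**Comparison theorem** (Johnston [J1, Theorem 1.1 and §7], using [BNR]). *Given finitely many quadruples $(p,q,r,\beta)$, there is such a modification with the following property. For each quadruple, the coefficient of $Q^\beta\vartheta_r$ in $\vartheta_p\vartheta_q\in R^{\log}(X)$ is the sum, over $\pi_*\tilde\beta=\beta$, of the coefficients of $Q^{\tilde\beta}\vartheta_r$ in $\vartheta_p\vartheta_q\in R^{\rm orb}(\tilde X)$.*

The theorem is stated in [J1] for projective log Calabi–Yau pairs. To apply it, add to $D$ the resolved fibres over $C\setminus C^\circ$ and enough smooth fibres. This does not affect curves in $D$.

## 3. Local cohomology

Put $S=\Lambda[y_1,\dots,y_n]$ and $\omega=S\,dy_1\wedge\dots\wedge dy_n$. In this section $R=S/I$ is any weight-graded quotient that is free over $\Lambda$ and reduces to $R_0$. Both mirror rings have this form, through $y_i\mapsto\vartheta_i$. Define
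$$\mathcal C=H^c_I(\omega),\qquad\mathcal C_N=H^c_I(\omega_N)=\mathcal C_0\otimes\Lambda_N .$$
The last equality holds because $I$ and $I_0$ have the same radical in $S_N$.

The Lie derivatives $\partial_i$ along $\partial/\partial y_i$ act on these modules, and so do the $\partial_H$. Let $F_j$ denote the submodule killed by $I^{j+1}$.

**Lemma 3.1.**

*(a) Let $\tau\in\Sigma$, possibly empty. An element of weight $k$ of $\mathcal C_N[y_\tau^{-1}]$ is the same as a family of $\Lambda_N$-linear maps of weight $k$,*
$$\lambda_\sigma:S_N[y_\sigma^{-1}]\to\Lambda_N\qquad(\sigma\supset\tau),$$
*such that $\lambda_\sigma=\lambda_{\sigma'}$ on $S_N[y_\rho^{-1}]$ whenever $\rho=\sigma\cap\sigma'$ is a wall. In these terms $(y_i\lambda)_\sigma(f)=\lambda_\sigma(y_if)$ and $(\partial_i\lambda)_\sigma(f)=-\lambda_\sigma(\partial f/\partial y_i)$.*

*(b) $F_j\mathcal C_N$ is a finitely generated $S_N$-module. In each weight, $F_j\mathcal C=\varprojlim F_j\mathcal C_N$.*

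*(c) $F_0\mathcal C$ is the relative dualizing module $\omega_R$, and it commutes with base change. It is freely generated by any of its weight-zero elements with nonzero image in $\mathcal C_0$.*

*Proof.* (a) It suffices to treat $N=0$. Let $E_\upsilon$ be the graded dual of $\mathbb C[y][y_\upsilon^{-1}]$. The dual of the Čech complex of $y_1,\dots,y_n$ is a graded injective resolution of $\omega_0$, with $E_\upsilon$ in position $n-|\upsilon|$. Taking $I_0$-torsion keeps exactly the terms with $\upsilon\in\Sigma$. Hence $H^i_{I_0}(\omega_0)=0$ for $i<c$, and
$$\mathcal C_0=\ker\Big(\bigoplus_\sigma E_\sigma\to\bigoplus_\rho E_\rho\Big).$$
An orientation of $\Sigma$ removes the signs in the differential. Inverting $y_\tau$ keeps the faces that contain $\tau$.

(b) By this vanishing, $\operatorname{Ext}^i_S(S/I^{j+1},\omega_N)$ is zero for $i<c$ and equals $F_j\mathcal C_N$ for $i=c$. Compute these groups using a resolution by finitely generated graded free modules. In each weight, $S=\varprojlim S_N$ is a limit of finite-dimensional spaces, so cohomology commutes with the limit. The same two statements about Ext therefore hold for $\omega$, and (b) follows.

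(c) By (a), the weight-zero part of $\mathcal C_0$ is spanned by the family $\Omega_0$ of constant-term functionals. The element $\Omega_0$ generates $F_0\mathcal C_0$; this is the standard description of the canonical module of $R_0$. The minimal resolution of $R_0$ has length $c$, and its last term has rank one. By flatness it lifts to a resolution of $R$ that stays exact after any base change. The claims follow by dualizing this resolution. ∎

Put $\operatorname{Res}_\sigma\lambda=\lambda_\sigma(1)$. This functional kills the images of the $\partial_i$ and commutes with $\partial_H$. On $\mathcal C_N$ it is independent of $\sigma$.

We have $R_N[y_\sigma^{-1}]=\Lambda_N[y_i^{\pm1}:i\in\sigma]$. On this chart, a form $\eta\in\omega_R$ corresponds to the local cohomology class of
$$\eta\wedge\bigwedge_{j\notin\sigma}\frac{dy_j}{y_j-\vartheta_j}.$$
Hence $\operatorname{Res}_\sigma\eta$ is the constant term of $\eta/\bigwedge_{i\in\sigma}d\log y_i$, with $\sigma$ ordered by the orientation. This is the normalized torus period.

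By (c), there is a unique $\Omega\in\omega_R$ of height zero with $\operatorname{Res}_\sigma\Omega=1$. Its contraction with the Euler vector field is the form $\Omega$ of the introduction.

We will construct a linear map $\psi:\mathbb H\to\mathcal C$, with values of weight zero and extended $\Lambda$-linearly, that has the following properties for $\gamma\in\mathbb H^j$.

- **(P1)** $\psi(\gamma)\in F_j\mathcal C$.
- **(P2)** $\partial_H\psi(\gamma)-\psi(H\star\gamma)\in\sum_i\partial_iF_j\mathcal C$ for all $H$.
- **(P3)** In $\mathcal C_0$, we have $\psi(1)=\Omega_0$, and $\psi(\gamma)=0$ for $j>0$.

These properties force $\psi(1)=\Omega$. To see this, let $\gamma_0$ be the degree-zero part of $\gamma$, and put $\phi(\gamma)=\operatorname{Res}_\sigma\psi(\gamma)-\gamma_0$. Then $\phi\equiv0$ modulo $\mathfrak m$, and $\partial_A\phi(\gamma)=\phi(A\star\gamma)$. Descending induction on the degree gives $\phi=0$.

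## 4. The period map for the orbifold ring

In this section $X$ is any model and $R=R^{\rm orb}$. Put
$$\mathcal Q_N=\mathfrak H\otimes\Lambda_N[x].$$
This is an $S_N$-module through the operators $y_i$ of (Q1), and $[y_i,x_j]=\delta_{ij}$.

Let $F_j\mathcal Q_N$ be the part of degree at most $j$. On the associated graded module, $y_i$ acts by $\vartheta_i\star_x$. By associativity, $I$ acts there by zero. Since there are no negative degrees,
$$I^{j+1}F_j\mathcal Q_N=0.\tag{4.1}$$

Filter $\mathcal Q_N$ by the value of $A\cdot\beta$. On the $a$-th graded piece, $\nabla_A$ acts as $a+A\cup$, and $A\cup$ is nilpotent. So the generalized kernel of $\nabla_A$ maps isomorphically onto $\mathcal Q_0$. It is preserved by $x_i$, $y_i$ and $\nabla_H$. We obtain weight-preserving isomorphisms
$$\mathcal Q_N\cong\mathcal Q_0\otimes\Lambda_N,\tag{4.2}$$
compatible as $N$ varies. They commute with $x_i$ and $y_i$, and they turn $\nabla_H$ into $\partial_H+H\cup$. They need not preserve $F_\bullet$.

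**Lemma 4.1.** *For each facet $\sigma$ and each $b\in\mathbb N^\sigma$ there are $\Lambda_N$-linear maps $\ell^b_\sigma:\mathcal Q_N[y_\sigma^{-1}]\to\Lambda_N$ of weight $-b$, compatible as $N$ varies, with the following properties.*

*(i) $\ell_\sigma^b(x_im)=0$ and $\ell^b_\sigma(\nabla_Hm)=\partial_H\ell^b_\sigma(m)$.*

*(ii) If $\rho=\sigma\cap\sigma'$ is a wall and $b\in\mathbb N^\rho$, then $\ell^b_\sigma=\ell^b_{\sigma'}$ on $\mathcal Q_N[y_\rho^{-1}]$.*

*(iii) On $R_N=F_0\mathcal Q_N$, the map $\ell^b_\sigma$ is the coefficient of $\vartheta_b$.*

*Proof.* We define the maps for $N=0$ and extend them by (4.2). It then suffices to check (i) and (ii) for $N=0$.

For a nonempty face $\tau$, the $x_i$ act on $\mathcal Q_0[y_\tau^{-1}]$ by the Leibniz rule. The module $G_\tau=\operatorname{gr}^F\mathcal Q_0[y_\tau^{-1}]$ is a direct limit of free $\mathbb C[x]$-modules, so it is flat. It is nonnegatively graded, so it is free. By (Q2), the weight-$k$ part of $G_\tau/(x)$ is $H^{\rm ev}(D_{\tau\cup\operatorname{supp}k})$.

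Take $\tau=\sigma$, so that $D_\sigma$ is a point. Then the elements $x^ay^k\cdot1$, with $a\in\mathbb N^n$ and $k\in\mathbb Z^\sigma$, form a basis of $\mathcal Q_0[y_\sigma^{-1}]$. Let $\ell^b_\sigma$ be the coefficient of $y^b\cdot1$. It kills the images of the $x_i$.

Only constant maps contribute to $\mathcal Q_0$. For $\gamma$ of positive degree, the projection formula therefore gives
$$y_\sigma[\gamma]_b=\gamma\cup y_\sigma\vartheta_b=[\gamma|_{D_\sigma}]_{b+e_\sigma}=0.\tag{4.3}$$
In particular $H\cup$ kills $1$ in $\mathcal Q_0[y_\sigma^{-1}]$. It commutes with the $x_i$ and $y_i$, so it is zero on this module. This proves (i).

For (ii), note that $D_\rho$ is a connected curve, so $H^{\rm ev}(D_\rho)$ is spanned by $1$ and $A$. By induction on the filtration, the weight-$b$ part of $\mathcal Q_0[y_\rho^{-1}]$ is spanned, modulo the images of the $x_i$, by $y^b\cdot1$ and $A\cup y^b\cdot1$. Both functionals take the values $1$ and $0$ on these two elements.

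For (iii), let $\lambda(m)$ be the coefficient of $\vartheta_b$ in $m|_{x=0}$, for $m\in\mathcal Q_N$. Quantum multiplication by $A$ raises degree, so $\lambda\nabla_A=\partial_A\lambda$. By (4.2), a $\Lambda_N$-linear functional with this property is determined by its reduction modulo $\mathfrak m$. The reductions of $\lambda$ and $\ell^b_\sigma$ agree, by (4.3) and because $\vartheta_b=y^b\cdot1$ in $\mathcal Q_0$. ∎

By Lemma 3.1(a) and Lemma 4.1(ii), the formula
$$\Pi(m)_\sigma(f)=\ell^0_\sigma(f\cdot m)$$
defines a weight-preserving $S_N$-linear map $\Pi:\mathcal Q_N\to\mathcal C_N$. By Lemma 4.1(i) and (4.1),
$$\Pi\,x_i=-\partial_i\,\Pi,\qquad\Pi\,\nabla_H=\partial_H\,\Pi,\qquad\Pi(F_j\mathcal Q_N)\subset F_j\mathcal C_N.\tag{4.4}$$

The next lemma shows that, modulo derivatives, $\Pi$ depends only on the restriction to $Y$.

**Lemma 4.2.** *Let $m\in F_j\mathcal Q_N$ have height zero, and suppose $\operatorname{res}(m|_{x=0})=0$. Then $\Pi(m)\in\sum_i\partial_iF_{j-1}\mathcal C_N$.*

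*Proof.* Call an element *good* if it satisfies the conclusion. By (4.4), the elements of $\sum x_iF_{j-1}\mathcal Q_N$ are good. Let $\mathfrak N\subset\mathfrak H$ be the part of $\ker(\operatorname{res})$ of height zero and degree at most $j$. We must show that all of $\mathfrak N\otimes\Lambda_N$ is good.

A nonzero weight of height zero has a negative entry. By (Q4), $\mathfrak N$ is therefore spanned by elements $a$ of two kinds:

- classes $[\gamma]_k$ with some $k_i<0$;
- Gysin images from some $D_i$, in weight zero.

In both cases (Q2) shows that, for every $M\ge1$, we can write $a=\vartheta_i^M\cdot a'$ in the Chen–Ruan ring. Here $a'$ has the same degree as $a$ and has height $-Mm_i$.

The module $F_j\mathcal C_N$ is finitely generated, so its heights are bounded below. Hence $\Pi(a')=0$ for large $M$, and $u=y_i^Ma'$ satisfies $\Pi(u)=0$.

By (Q3), $\operatorname{res}(u)=(\partial/\partial x_i)^M\operatorname{res}(a')=0$. Thus $u|_{x=0}$ is a good element of $\mathfrak N\otimes\Lambda_N$. It equals $a$ modulo $\mathfrak m$ and terms of lower degree. Since $\mathfrak m$ is nilpotent in $\Lambda_N$, such elements generate $\mathfrak N\otimes\Lambda_N$. ∎

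**Proposition 4.3.** *Choose a graded linear section $s:\mathbb H\to H^{\rm ev}(X)$. Then $\psi(\gamma)=\Pi([s\gamma]_0)$ satisfies (P1) and (P2), and $\psi(1)$ generates $\omega_R$.*

*Proof.* By (4.4) and Lemma 3.1(b), the formula defines an element of $F_j\mathcal C$ for $\gamma\in\mathbb H^j$. Apply Lemma 4.2 to
$$\nabla_H[s\gamma]_0-[s(H\star\gamma)]_0\in F_{j+1}\mathcal Q_N,$$
using (Q3). This gives (P2) in every $\mathcal C_N$.

The tuples of elements of $F_j\mathcal C_N$, of weights $e_1,\dots,e_n$, that realize (P2) form a nonempty finite-dimensional affine space. An inverse limit of such spaces is nonempty, so (P2) holds in $\mathcal C$.

Finally $\operatorname{Res}_\sigma\psi(1)=1$, so Lemma 3.1(c) applies. ∎

## 5. Passage to the logarithmic ring

From now on $X$ is semistable. Let $\pi:\tilde X\to X$ be a smooth projective toroidal modification, and choose $\tilde P$ with $\pi_*\tilde P\subset P$.

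A class $\tilde\beta$ is determined by its weight and by $\pi_*\tilde\beta$. So $Q^{\tilde\beta}\mapsto Q^{\pi_*\tilde\beta}$ defines a homomorphism $\tilde\Lambda\to\Lambda$ that is injective on each weight space. Put
$$R'=R^{\rm orb}(\tilde X)\otimes_{\tilde\Lambda}\Lambda .$$
This ring has a basis $\vartheta'_p$, $p\in B$, where $\vartheta'_p$ has weight $p\in\mathbb Z^n$.

**Lemma 5.1.** *Let $R$ be either mirror ring of $X$. For every $N$ there is a modification $\tilde X$ such that $y_i\mapsto\vartheta'_{e_i}$ gives a presentation $R'=S/I'$ with $R'_N=R_N$ as quotients of $S_N$.*

*Proof.* For $R^{\rm orb}$ take $\tilde X=X$.

For $R^{\log}$, use the comparison theorem to match all structure constants with $A\cdot\beta\le N$ in heights at most $d+2$. The ideal $I_0$ is generated in these heights, and by flatness so is $I$. We obtain a graded homomorphism $R_N\to R'_N$. It suffices to show that it is bijective modulo $\mathfrak m$.

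Modulo $\mathfrak m$, both rings have one basis vector in each weight $p\in B$, and $y_\sigma\mapsto\vartheta'_{e_\sigma}$. We also have $(\vartheta'_p)^M=\vartheta'_{Mp}$ modulo $\mathfrak m$. Indeed, a class contributing to this product has weight zero on $\tilde X$ and is killed by $\pi_*$, so it is zero.

Every $y^p$ with $p\in B$ divides a power of some $y_\sigma$. Its image is therefore nonzero. ∎

**Proposition 5.2.** *For either mirror ring there is a map $\psi$ satisfying (P1)–(P3).*

*Proof.* We first construct such a map for the ring $R'$ of Lemma 5.1.

Apply Proposition 4.3 to $\tilde X$, with a section of the form $\pi^*s$, and change base to $\Lambda$. The resulting map $\tilde\psi$ takes values in the local cohomology of $S[y']$, where the extra variables $y'_e$ correspond to the exceptional divisors.

Choose homogeneous $f_e\in S$ such that $u_e=y'_e-f_e$ vanishes in $R'$. In the coordinates $(y,u)$, this local cohomology module is
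$$\mathcal C'\otimes\mathbb C[u_e^{-1}]\cdot\bigwedge_e\frac{du_e}{u_e},\qquad\text{where }\mathcal C'=H^c_{I'}(\omega).$$
Let $\psi'$ be the composite of $\tilde\psi$ with the residue in the variables $u$.

The residue is $S$-linear, so it preserves $F_j$. It is an isomorphism on $F_0$, and it kills derivatives in $u$. The coordinate change alters $\partial_i$ and $\partial_H$ only by $S$-linear combinations of the $\partial/\partial u_e$. Hence $\psi'$ satisfies (P1) and (P2).

By Lemma 3.1(c), $\psi'(1)$ generates $\omega_{R'}$. After rescaling $\psi'$ by a complex number, $\psi'(1)$ reduces to $\Omega_0$.

Now let $\gamma$ have positive degree. Work on $\tilde X$ modulo the monomials $Q^{\tilde\beta}$ with $\pi_*\tilde\beta\ne0$. All remaining curves are contracted by $\pi$, so cup product with $\pi^*s\gamma$ commutes with the operators $y_i$. By weights, $y_\sigma\cdot1$ is a multiple of $\vartheta_{e_\sigma}$, and the stratum of $\vartheta_{e_\sigma}$ lies over the point $D_\sigma$. Hence $y_\sigma[\pi^*s\gamma]_0=0$ modulo these monomials.

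It follows that $y_\sigma\psi'(\gamma)=0$ in $\mathcal C_0$. The weight-zero part of $\mathcal C_0$ is $\mathbb C\Omega_0$, and $y_\sigma\Omega_0\ne0$. So $\psi'$ satisfies (P3).

Since $R'_N=R_N$, conditions (P1)–(P3) for $R$ have a solution in $\mathcal C_N$, for every $N$. The solutions, together with the homogeneous elements realizing (P2), form a nonempty finite-dimensional affine space. This space depends only on $R_N$, and not on $\tilde X$. The inverse limit over $N$ is nonempty, and Lemma 3.1(b) finishes the proof. ∎

We also need the fact that theta coefficients are torus periods.

**Lemma 5.3.** *In the situation of Lemma 5.1, let $b\in B$ have support $\tau$. There is $g_b\in R_N[y_\tau^{-1}]$ such that, for every $f\in R_N$ and every $\sigma\supset\tau$, the coefficient of $\vartheta'_b$ in $f$ is $\operatorname{Res}_\sigma(fg_b\Omega)$.*

*Proof.* Let $\tilde\sigma$ be a facet for $\tilde X$ whose cone contains $b$. In the limit, Lemma 4.1 gives a homogeneous functional
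$$R^{\rm orb}(\tilde X)[y_{\tilde\sigma}^{-1}]\to\tilde\Lambda$$
that extends the coefficient of $\vartheta_b$. Change base to $\Lambda_N$.

Modulo $\mathfrak m$, each $\vartheta'_p$ is a nonzero multiple of $y^p$. So for any face $\tilde\upsilon$, inverting $y_{\tilde\upsilon}$ in $R_N$ is the same as inverting $y_\upsilon$, where $\upsilon$ is the smallest face of $\Sigma$ whose cone contains that of $\tilde\upsilon$.

The facets $\tilde\sigma$ that lie in a given $\sigma$ and contain $b$ are connected through walls that contain $b$ and meet the interior of $\sigma$. By Lemma 4.1(ii), they all define the same functional on $R_N[y_\sigma^{-1}]$. The same lemma, applied to a wall $\tilde\rho\subset\rho$ containing $b$, shows that these functionals agree on $R_N[y_\rho^{-1}]$.

By Lemma 3.1(a) and (c), they define an element of $F_0\mathcal C_N[y_\tau^{-1}]=R_N[y_\tau^{-1}]\,\Omega$. ∎

## 6. Proof of Theorem A

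We show that the ideal of the non-canonical locus would be spanned by theta functions. A count of rational curves then rules this out.

### 6.1 A nonzero structure constant

**Lemma 6.1.** *Let $\tau\in\Sigma$ be neither empty nor a facet. There is an integer $a_\tau$, independent of $\tilde X$, with the following property. For every $\tilde X$ there are $p_1,p_2,b\in B$, with $\operatorname{supp}p_1\supsetneq\tau=\operatorname{supp}b$, such that the coefficient of $\vartheta'_b$ in $\vartheta'_{p_1}\vartheta'_{p_2}$ is nonzero modulo $\mathfrak m_{a_\tau}$.*

*Proof.* The class $-K_{D_\tau}$ is effective and nonzero, so $D_\tau$ is uniruled [MM]. Let $a_\tau$ be the $A$-degree of a covering family of rational curves.

Choose a face $\tilde\tau$ whose cone lies in that of $\tau$ and has the same dimension. Then $V=\tilde D_{\tilde\tau}$ maps birationally to $D_\tau$. The other components of $\tilde D$ cut out an anticanonical divisor $\partial V$. Fix a very general point $v\in V$.

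*Step 1: freeness.* Let $f:\mathbb P^1\to V$ be nonconstant, with $f(1)=v$ and $f^{-1}(\partial V)\subset\{0,\infty\}$. Maps with prescribed contact orders at $0$ and $\infty$ form countably many families. Since $v$ is very general, $f$ lies in a family for which evaluation at $1$ is submersive at $f$. So $f^*T_V(-\log\partial V)$ is generically generated by sections. It has degree zero, so it is trivial.

Both $0$ and $\infty$ must then map to $\partial V$. Otherwise $df$ would embed a line bundle of positive degree in a trivial bundle. Hence every rational curve through $v$ meets $\partial V$ in at least two points of its normalization.

*Step 2: a curve with two boundary points.* Order classes lexicographically by their degrees against $\pi^*A$ and then an ample class. Among the rational curves through $v$ of minimal class, choose one with the least number $l$ of boundary points. Call its class $\beta$. Then $\pi^*A\cdot\beta\le a_\tau$.

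We claim that $l=2$. Since $\partial V=-K_V$, the curves through $v$ with the same contact orders form a family of dimension at least $l-2$. If $l\ge3$, complete a one-dimensional subfamily to a family of one-pointed stable maps.

By minimality of $\beta$, all domains in this family are irreducible. By minimality of $l$, the boundary points never collide. After a finite base change, we thus have a $\mathbb P^1$-bundle over a complete curve with $l+1$ disjoint sections, one of which is contracted to $v$. The bundle is trivial and the sections are constant. By the rigidity lemma the family of maps is constant, which is a contradiction.

Let $q_1,q_2$ be the two contact orders. They are nonzero and supported outside $\tilde\tau$. For large $M$ put
$$p_a=Me_{\tilde\tau}+q_a\quad(a=1,2),\qquad b=p_1+p_2-(\tilde D_i\cdot\beta)_i .$$
Then $b$ has support $\tilde\tau$. As points of $B$, the elements $p_1$ and $b$ have the required supports.

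*Step 3: positivity.* Consider a twisted stable map of class $\beta$ to the root stack, with contact orders $p_1,p_2,-b$ and with third marking over $v$. We take the root orders much larger than $M$.

Let $i\in\tilde\tau$. Each component on a path between two markings has a special point whose contact order with $\tilde D_i$, reduced modulo the root order, is at least $M-O(1)$. If the component were not contained in $\tilde D_i$, its intersection number with $\tilde D_i$ would be at least this large. That is impossible for large $M$. So all these components map into $V$.

These components connect $v$ to $\partial V$, so one of them is nonconstant and passes through $v$. By minimality it has class $\beta$, and all other components of the curve are contracted.

By Step 1, this component meets $\partial V$ in at least two points. These are special points, because the root orders are large. It has a third special point over $v$. There are only three markings, so stability forces the domain to be irreducible.

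Conversely, the curve of Step 2 lifts to such a twisted map.

For any such map, pull back the tangent bundle of the root stack and push it forward to the coarse curve. The directions along $V$ give $f^*T_V(-\log\partial V)$, which is trivial. The normal direction $i\in\tilde\tau$, with root order $r_i$, gives a line bundle of degree
$$\frac{\tilde D_i\cdot\beta-2M-(r_i-b_i)}{r_i}=-1 .$$
So the map is unobstructed, and evaluation to $V$ at the third marking is étale there.

The fibre over $v$ is therefore nonempty, finite and reduced. Hence $\langle\vartheta_{p_1},\vartheta_{p_2},[\mathrm{pt}]_{-b}\rangle_\beta>0$. The lemma follows because $\tilde\Lambda\to\Lambda$ is injective on weight spaces. ∎

### 6.2 The non-canonical locus

Let $\mathbf k$ be the algebraic closure of the fraction field of $\mathbb C[\Gamma]$, and write $\zeta^\beta$ for the monomials. The substitution
$$Q^\beta\mapsto\zeta^\beta t^{A\cdot\beta}\tag{6.1}$$
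embeds $\mathbb K$ in $\mathbf k((t))$ and $\Lambda_N$ in $\mathbf k[t]/t^{N+1}$. It turns $\partial_A$ into $t\partial_t$.

Fix $N\ge\max_\tau a_\tau$, and choose $\tilde X$ as in Lemma 5.1.

**Proposition 6.2.** *Let $T$ be a smooth affine curve over $\mathbf k$, with a point $0$ and a coordinate $t$ at $0$. Let $\mathcal R$ be a flat height-graded quotient of $\mathcal O(T)[y]$ with*
$$\mathcal R/t^{N+1}=R_N\otimes_{\Lambda_N}\mathbf k[t]/t^{N+1}.$$
*Then the generic fibre of $\operatorname{Proj}\mathcal R$ has rational singularities.*

*Proof.* After shrinking $T$, the scheme $\mathcal Z=\operatorname{Spec}\mathcal R$ is reduced and Gorenstein, and $\Omega$ modulo $t^{N+1}$ lifts to a generator $\Omega$ of $\omega_{\mathcal Z/T}$ of height zero. Put $\Theta=\Omega\wedge d\log t$, so that $\omega_{\mathcal Z}=t\mathcal R\,\Theta$.

Let $J\subset\mathcal R$ be the ideal of those $f$ for which $f\Theta$ is regular on a resolution of $\mathcal Z\setminus\{t=0\}$. It is height-graded and $t$-saturated. Let $J_0=J/tJ\subset R_0\otimes\mathbf k$, and put
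$$\Sigma_J=\{\tau\in\Sigma:y_\tau\notin J_0\}.$$
We make two claims.

1. $J_0$ is spanned by the monomials $y^q$ with $\operatorname{supp}q\notin\Sigma_J$.
2. If $\tau\in\Sigma_J$, $\sigma\supset\tau$ and $f\in J[y_\tau^{-1}]$, then $\operatorname{Res}_\sigma(f\Omega)=0$ in $\mathbf k[[t]]$.

To prove them, spread out all the data, including the resolution, over a finitely generated subring of $\mathbf k$. Then reduce at a general closed point, of large characteristic $p$.

The Cartier operator $\mathsf C$ on rational top forms preserves $\omega_{\mathcal Z}$, because it is the trace of Frobenius. It also preserves regular forms on the resolution. Define $\Phi$ by $\mathsf C(f\Theta)=\Phi(f)\Theta$. Then $\Phi(h^pf)=h\Phi(f)$ and $\Phi(t\mathcal R)\subset t\mathcal R$. Hence $\Phi(t^{1-p}\mathcal R)\subset\mathcal R$. Since $J$ is saturated,
$$\Phi(t^{1-p}J)\subset J.\tag{6.2}$$

On the completed chart of a facet $\sigma$, expand forms in the monomials $t^my^q\,d\log t\wedge\bigwedge_{i\in\sigma}d\log y_i$. The operator $\mathsf C$ discards the terms with $p\nmid(m,q)$. In the remaining terms it divides the exponents by $p$ and takes $p$-th roots of the coefficients. In particular, modulo $t$, the map $\Phi$ sends $y^q$ to $y^{q/p}$ if $p\mid q$, and to zero otherwise.

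For claim 1, let $f=\sum a_qy^q\in J_0$, let $a_q\ne0$, and put $\tau=\operatorname{supp}q$. If $p$ exceeds all exponents in $f$, then
$$\Phi(y^{pe_\tau-q}f)=a_q^{1/p}y_\tau .$$
By (6.2), $y_\tau\in J_0$ in every general reduction. Hence $y_\tau\in J_0$ in characteristic zero, and claim 1 follows.

For claim 2, let $a$ be the coefficient of $t^m$ in $\operatorname{Res}_\sigma(f\Omega)$, and take $p>m$. By (6.2), $\Phi(t^{-m}f)\in J[y_\tau^{-1}]$. Modulo $t$, its constant term on the chart of $\sigma$ is $a^{1/p}$. By claim 1, every monomial in $J_0[y_\tau^{-1}]$ involves some $y_j$ with $j\notin\tau$. So this constant term vanishes. Thus $a=0$ in every general reduction, and therefore $a=0$.

Suppose now that $\Sigma_J$ has a nonempty face, and let $\tau$ be a maximal one. It is not a facet, because $\mathcal Z$ is smooth at the generic points of $\{t=0\}$.

By claim 2 and Lemma 5.3, the image of $J$ in $\mathcal R/t^{N+1}$ lies in the span of the $\vartheta'_q$ with $\operatorname{supp}q\notin\Sigma_J$. By claim 1 and Nakayama's lemma, it equals this span. So the span is an ideal. But in the notation of Lemma 6.1, it contains $\vartheta'_{p_1}$ and does not contain $\vartheta'_{p_1}\vartheta'_{p_2}$. This is a contradiction.

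Hence $J_0$ contains every $y_i$. By properness, $J$ has no zeros on the generic fibre of $\operatorname{Proj}\mathcal R$. So $\Theta$ is regular on a resolution of the punctured cone over that fibre. This cone is Gorenstein, so by Kempf's criterion [KKMS] it is normal with rational singularities. The same then holds for the fibre. ∎

*Proof of Theorem A.* Through (6.1), $R$ defines a $\mathbf k[[t]]$-point of the Hilbert scheme of graded ideals with the Hilbert function of $I_0$. The locus where $\operatorname{Proj}$ does not have rational singularities is closed [El].

If $\check Y$ did not have rational singularities, the arc would lie in this locus. By Greenberg's approximation theorem [Gr], so would an algebraic arc that agrees with it modulo $t^{N+1}$. This contradicts Proposition 6.2.

By Lemma 3.1(c) and its proof, the cone over $\check Y$ is Gorenstein, and $\Omega$ trivializes $\omega_{\check Y}$. Rational Gorenstein singularities are canonical. The cone has depth at least two, so $\check Y$ is geometrically connected. Being normal, it is geometrically integral. ∎

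## 7. Proof of Theorem B

### 7.1 The horizontal map

Let $Z\subset\mathbb A^n_{\mathbb K}$ be the cone over $\check Y$. Choose a dense affine open subset $U\subset\check Y$ whose preimage in $Z$ has the form $U\times\mathbb G_m$ and is étale over the coordinates $y_i$, $i\in\sigma$.

The formal neighbourhood of this preimage has normal coordinates $u_j=y_j-\vartheta_j$, for $j\notin\sigma$. As in Proposition 5.2, the residue in the $u_j$ maps $\mathcal C$ to top forms on $U\times\mathbb G_m$. It has the following properties:

- on $F_0\mathcal C$ it is restriction of forms;
- it kills $\partial_j$ for $j\notin\sigma$;
- it turns $\partial_i$ for $i\in\sigma$, and $\partial_H$, into the Lie derivatives along their lifts to $U\times\mathbb G_m$.

On de Rham cohomology, the $\partial_i$ therefore act by zero and $\partial_H$ acts by the Gauss–Manin connection. Take the further residue along $\mathbb G_m$ and apply Proposition 5.2. We obtain a horizontal map
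$$\mathbb H\otimes\mathbb K\to H^d_{\rm dR}(U/\mathbb K),\qquad1\mapsto[\Omega].$$

We claim that $\mathcal V$ injects into $H^d_{\rm dR}(U)$. The kernel $E$ of $H^d(W)\to H^d(U)$ is a subconnection. It is supported on a divisor, so it is orthogonal to $\Omega$, and hence to $\mathcal V$. Also $\mathcal V$ is primitive for any polarization, because $\Omega$ is.

After embedding $\mathbb K$ in $\mathbb C$, the intersection of $E$ with the primitive cohomology is a Hodge substructure of a polarized Hodge structure. The pairing on it is therefore nondegenerate, so $E\cap\mathcal V=0$.

This gives the horizontal surjection $\Psi:\mathcal A\to\mathcal V$.

### 7.2 Maximal unipotence

Extend scalars by (6.1), and fix an isomorphism $\mathbf k\cong\mathbb C$. After replacing $A$ by a multiple, a resolution of $\check Y$ has a projective semistable model $\mathcal W$ over $\mathbf k[[t]]$ that dominates $\operatorname{Proj}(R\otimes\mathbf k[[t]])$.

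We use the following standard facts about limit mixed Hodge structures [St]; for a formal base see [IKN, Fu].

- The logarithmic de Rham cohomology $\mathcal L=H^d(\mathcal W,\Omega^\bullet_{\log})$ is the canonical lattice. Its residue $\mathsf N$ is nilpotent, and $\mathcal L\cap F^d=H^0(\omega_{\mathcal W})$.
- The space $\mathcal L/t\mathcal L$ carries a mixed Hodge structure whose weight filtration is the monodromy filtration.
- The top quotient $\operatorname{gr}_{2d}=(\mathcal L/t\mathcal L)/\ker\mathsf N^d$ has type $(d,d)$. It is detected by iterated residues at the $(d+1)$-fold points of the central fibre.

We regard $\mathsf N$ as a horizontal endomorphism. Horizontal maps between connections with unipotent monodromy commute with $\mathsf N$ and preserve canonical lattices.

On the quantum side the canonical lattice is $\mathbb H\otimes\mathbf k[[t]]$. The endomorphism $\mathsf N$ is conjugate to $A\cup$ by an operator $L$ such that $L-1$ raises degree. Hence $\mathsf N^d=A^d\cup$.

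Since $1$ lies in the canonical lattice, $\Omega\in H^0(\omega_{\mathcal W})$. Restrict $\Omega$ to the strict transform of a coordinate $\mathbb P^d$ in the central fibre. There it is the toric form $\bigwedge d\log(y_i/y_{i_0})$, and its poles lie on the double locus.

On any dense open subset of the torus, this form has a nonzero class in the top weight quotient of cohomology. It therefore has a nonzero iterated residue at some $(d+1)$-fold point. So $\Omega$ has nonzero image in $\operatorname{gr}_{2d}$.

By Theorem A, $h^{d,0}(W)=1$, so $\operatorname{gr}_{2d}$ is one-dimensional. By Poincaré duality, the form $\int\alpha\wedge\mathsf N^d\alpha'$ is nondegenerate on it. Hence
$$\int_W\Omega\wedge\mathsf N^d\Omega\ne0 .$$
It follows that $A^d=\mathsf N^d1$ is a nonzero multiple of the point class, that it lies in $\mathcal A$, and that $c_0\ne0$.

The endomorphism $\mathsf N$ is skew, and $\mathsf N^dH=0$ for $H\in\mathbb H^1$. Therefore
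$$\partial_Hc_0=\int_W\Psi(H)\wedge\Psi(\mathrm{pt})=0 .$$
So $c_0\in\mathbb C^\times$. This proves (a).

### 7.3 Pairings and filtrations

Assume the hypothesis of (b). We have
$$\nabla_{H_1}\cdots\nabla_{H_j}1=H_1\star\cdots\star H_j+(\text{terms of lower degree}).$$
The quantum products reduce to cup products at $Q=0$. By induction, the derivatives of $1$ of order at most $j$ span $\mathbb H'^{\le j}\otimes\mathbb K$. Thus $\mathcal A=\mathbb H'\otimes\mathbb K$, and Griffiths transversality gives $\Psi(\mathbb H'^{\le j})\subset F^{d-j}$.

It follows that $\int_W\Omega\wedge\Psi(\gamma)=c_0\langle1,\gamma\rangle$ for all $\gamma\in\mathcal A$. This gives the formula for the Yukawa coupling.

The flat pairings $\int_W\Psi\gamma\wedge\Psi\gamma'$ and $c_0\langle\gamma,\gamma'\rangle$ agree for $\gamma=1$. Since $1$ generates $\mathcal A$, they agree everywhere.

If the pairing on $\mathbb H'$ is nondegenerate, $\Psi$ is therefore injective. Finally, $\Psi^{-1}(F^{d-j})$ is orthogonal to $\mathbb H'^{\le d-j-1}$, so it equals $\mathbb H'^{\le j}\otimes\mathbb K$. This proves Theorem B and Corollary C. ∎

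## 8. Proof of Corollary D

We may assume the hypotheses of Corollary C.

The pair $(W,\Omega)$ is defined over a finitely generated extension of $\mathbb C$. So it is pulled back, along a dominant morphism $\operatorname{Spec}\mathbb K\to\mathcal B^\circ$, from a smooth projective family with a relative $3$-form over a smooth complex variety $\mathcal B^\circ$. Let $\mathcal B$ be a smooth projective compactification with normal crossing boundary.

**A monomial chart.** Choose integral classes $A_1,\dots,A_s$ that are positive on $P\setminus0$ and form a basis of $\operatorname{Hom}(\Gamma,\mathbb Q)$. Substitute $Q^\beta=\prod q_i^{A_i\cdot\beta}$.

If the rays of the $A_i$ are close to one generic ray, any given finite set of nonzero elements of $\mathbb C[[P]]$ become monomials times units in $\mathbb C[[q]]$, and these monomials are totally ordered by divisibility. Apply this to the homogeneous coordinates of our point of $\mathcal B$, and to an equation vanishing on the boundary.

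The point then extends to a morphism $\operatorname{Spec}\mathbb C[[q]]\to\mathcal B$. In local coordinates $u_a$ at its centre, it has the form
$$u_a=q^{m_a}e^{z_a}\ \text{ for boundary coordinates},\qquad u_a=z_a\ \text{ for the others},$$
where $z=\hat z(q)$ is a tuple of formal power series.

**Periods.** Now treat $q$ and $z$ as independent analytic variables. After scaling the $A_i$, the monodromies around $q_i=0$ are unipotent. The Gauss–Manin connection has regular singularities, so the period vector of $\Omega$ is
$$\exp\Big(\sum_i\mathsf N_i\log q_i\Big)\,w(q,z).$$
Here the $\mathsf N_i$ are constant and nilpotent, and $w$ is convergent up to a monomial denominator in $q$.

The fundamental solution of the quantum connection sends $1$ to the $J$-function
$$e^{\sum A_i\log q_i}\big(1+a(q)+b(q)\big).$$
Here $a$ takes values in $H^4(Y)$ and $b$ takes values in $H^6(Y)$, and
$$\int_Yb=-2\sum_{\beta\ne0}\mathrm{GW}_\beta\,Q^\beta .$$
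In these two flat frames $\Psi$ is a constant injective map $\Psi_0$, which preserves pairings up to a nonzero scalar. Comparing the terms without logarithms gives
$$w(q,\hat z(q))=\Psi_0\big(1+a(q)+b(q)\big).$$

**Approximation.** After clearing the denominator, the condition
$$w(q,z)\in\Psi_0\big(1+H^4(Y)+H^6(Y)\big)$$
is a system of convergent equations, and $\hat z(q)$ is a formal solution. By Płoski's form of Artin approximation [Pl], there is a convergent solution $z(q,\xi)$, depending on extra parameters $\xi$, such that $\hat z(q)=z(q,\hat\xi(q))$ for some formal $\hat\xi$ without constant term. Write
$$w(q,z(q,\xi))=\Psi_0\big(1+a(q,\xi)+b(q,\xi)\big).$$

Griffiths transversality gives $\int\Omega\wedge\nabla_{\partial/\partial\xi}\Omega=0$. The exponential factor preserves the pairing and is independent of $\xi$. Hence
$$0=\langle1+a+b,\ \partial_\xi a+\partial_\xi b\rangle=\int_Y\partial_\xi b .$$
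So $b(q,\xi)$ is independent of $\xi$, and $b(q)=b(q,\hat\xi(q))=b(q,0)$ converges. Cauchy's estimates give the exponential bound. ∎
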